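\documentclass[a4paper,11pt,DIV=15,parskip=half-,abstract=true]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\lc}{\lambda_{\mathrm{cyl}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Self-shrinkers with the fourth lowest entropy have genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The plane, the sphere and the cylinder are the three embedded self-shrinkers in $\R^3$ with least entropy.
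We prove that every self-shrinker at the next entropy level has genus one, Morse index five and at most two ends, and that a gap separates this level from all self-shrinkers of higher genus.
No compactness, symmetry or asymptotic behaviour is assumed.
The proof counts neck pinches along loops of surfaces and uses the Allen--Cahn equation to carry this count through conical singularities, where mean curvature flow need not be unique.
\end{abstract}

\section{Introduction}

Magnifying a mean curvature flow at a singular point produces a solution which moves by homotheties \cite{Huisken}.
For closed embedded surfaces in $\R^3$, the profile of this solution is smooth and has multiplicity one \cite{BK}.
The possible profiles are ordered by their entropy.
Since entropy does not increase along the flow, this order tells us which singularities a given surface is able to form.

\begin{definition}
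Given a surface $\Sigma\subset\R^3$, a point $x\in\R^3$ and a scale $r>0$, let
\[
F_{x,r}(\Sigma):=\frac1{4\pi r^2}\int_\Sigma e^{-\frac{|y-x|^2}{4r^2}}\,d\mathcal H^2(y).
\]
We call $F:=F_{0,1}$ the \emph{Gaussian area} and $\lambda:=\sup_{x,r}F_{x,r}$ the \emph{entropy}.
A \emph{self-shrinker} is a smooth, properly embedded surface without boundary which satisfies $H=\frac12\langle x,\nu\rangle$.
Its \emph{Morse index} is the index on $C_c^\infty(\Sigma)$ of the quadratic form
\[
Q(u):=-\int_\Sigma u\,Lu\;e^{-|x|^2/4},\qquad L:=\Delta_\Sigma-\tfrac12\langle x,\nabla\,\cdot\,\rangle+|A|^2+\tfrac12 .
\]
\end{definition}

Every self-shrinker satisfies $\lambda(\Sigma)=F(\Sigma)<\infty$ \cite{CM,DX}.
Any two self-shrinkers intersect \cite{CMF}, so each of them is connected.
Those of genus zero are the plane, the sphere and the cylinder \cite{Brendle}, with entropies $1$, $4/e$ and $\lc=\sqrt{2\pi/e}$.
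Colding, Ilmanen, Minicozzi and White \cite{CIMW} showed that the sphere has least entropy among closed self-shrinkers, and Bernstein and L.~Wang \cite{BW} proved that these three values are the lowest of all.
The next level is therefore
\[
\Lambda:=\inf\{F(\Sigma)\mid\Sigma\text{ is a self-shrinker of positive, possibly infinite, genus}\}.
\]
It is the least entropy of a singularity which is neither a round point nor a neck pinch.

Many surfaces compete for this infimum.
There are the tori of Angenent \cite{Angenent} and Palasek \cite{Palasek}.
Ketover \cite{Ketover} found self-shrinkers of every genus with entropy below $2$, so high genus does not force high entropy.
In particular $\Lambda<2$, which also follows from \cite{DN}.
Buzano, Nguyen and Schulz \cite{BNS} constructed a noncompact self-shrinker $\Theta_g$ of each genus $g$.
They obtained the numerical value $F(\Theta_1)\approx1.7143$ and conjectured that $\Theta_1$ has Morse index five.
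The closest earlier work on $\Lambda$ is by Chu and Sun \cite{CS}.
They noted that $\Lambda$ is attained and proved that no minimiser is rotationally symmetric.
They also showed that a self-shrinker with least entropy \emph{among those of genus one} is either noncompact or has index five.
This left open the genus of a minimiser, and it gave no information in the noncompact case, which is the one suggested by the numerics.
We determine both the genus and the index.

\begin{theorem}\label{thm:main}
Every self-shrinker in $\R^3$ with entropy $\Lambda$ has genus one, Morse index five and at most two ends.
Moreover, there exists $\delta>0$ such that every self-shrinker with entropy less than $\Lambda+\delta$ has genus at most one and at most two ends.
\end{theorem}

In particular, a self-shrinker of index five exists.
Translations and dilations account for four of its unstable directions, so it has exactly one direction in which the entropy decreases to second order.
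It also follows that a closed embedded surface of any genus with entropy less than $\Lambda+\delta$ can only form singularities of genus zero or one.

Theorem~\ref{thm:main} is a counterpart of the theorem of Marques and Neves \cite{MN} that the Clifford torus has least area among the minimal surfaces of positive genus in the three-sphere.
As in their work, we bound the index of a minimiser first and then deduce its topology.
The following estimate takes the place of Urbano's theorem \cite{Urbano}.

\begin{theorem}\label{thm:index}
A self-shrinker $\Sigma$ of finite genus $g\geq1$ with $e$ ends satisfies
\[
\ind(\Sigma)\geq4+\tfrac13\bigl(2g+\max\{e-1,0\}\bigr).
\]
In particular, its index is at least five, and equality implies $g=1$ and $e\leq2$.
\end{theorem}

The proof uses harmonic one-forms as in Ros \cite{Ros}.
Impera, Rimoldi and Savo \cite{IRS} applied this method to bound the index of self-shrinkers in terms of their topology.
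What matters here is the additive constant, which excludes genus two at index five.

Unlike in the three-sphere, there is no explicit candidate for the minimiser.
We do not prove that it is unique, or that it is noncompact.
The following statement, suggested by \cite{BNS} and \cite{CS}, remains open.

\begin{conjecture}
Up to rotations, $\Theta_1$ is the only self-shrinker with entropy $\Lambda$.
\end{conjecture}

Section~\ref{sec:exist} collects the facts about weak flows that we need and proves compactness below entropy~$2$.
In Section~\ref{sec:count} we define a signed count of singularities along paths of surfaces and show that it vanishes on loops near a cone.
Section~\ref{sec:index} contains the proofs of the two theorems.

If a minimiser had index at least six, then its two one-sided perturbations could be joined by a path with entropy below $\Lambda$.
At one end of this path the flow pinches all handles from one side, and at the other end it pinches them from the other side.
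For tori, Chu and Sun \cite{CS} showed that such a change forces a singularity of positive genus.
The difficulty in the noncompact case is that the handles need not pinch at all.
The flow out of the asymptotic cone can be nonunique \cite{IW,Ketover} and can carry expanding handles \cite{HMW}, while closing up the cone may raise the entropy above $\Lambda$.
We therefore complete the path to a loop by passing through surfaces of genus zero, and compute an integer invariant of this loop in two ways.
Topology shows that it is at least the genus.
On the other hand, the loop can be contracted by changes at a tiny scale.
These changes may create nonuniqueness for mean curvature flow, but not for the Allen--Cahn equation, and this shows that the invariant is zero.
One-sided perturbations are used as in \cite{CIMW,BW,CCMS}.

\section{Existence of a minimiser}\label{sec:exist}

\subsection{Weak flows}

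\begin{definition}
A \emph{flow} $\M$ is a unit-regular integral Brakke flow $\{\mu_t\}$ of finite entropy in $\R^3$, together with sets $\Omega_t$ depending continuously on $t$ in $L^1_{\mathrm{loc}}$, such that
\begin{enumerate}[label=(\roman*),nosep]
\item the indicator function of $\Omega_t$ is locally constant in spacetime away from the support of $\M$;
\item for almost every $t$, the multiplicity of $\mu_t$ is odd precisely on the reduced boundary of $\Omega_t$, up to a null set.
\end{enumerate}
A \emph{body} is a bounded open set with smooth boundary.
Its \emph{genus} is the sum of the genera of its boundary components.
\end{definition}

Flows with uniform local area bounds subconverge to a flow, and the convergence is smooth near regular points of the limit \cite{Ilm94,W05,W09}.
By the clearing-out lemma, the sets $\Omega_t$ are uniformly $\frac12$-H\"older in $L^1_{\mathrm{loc}}$, so they converge at every time.
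We rely on the following results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}[label={\normalfont(\roman*)}]
\item\label{k:ancient} \textup{\cite{CHH}} An ancient flow with entropy at most $\lc$ is empty, a static plane, a round shrinking sphere or cylinder, a bowl soliton or an ancient oval.
\item\label{k:unique} \textup{\cite{CHH,HW,CCMS}} Every body has an outer flow, defined for all times.
Suppose that up to time $T$ its singularities are spheres and cylinders of multiplicity one.
Then on $[0,T]$ it is the only flow starting from this body, its support is the level set flow of the boundary, and it is smooth at almost every time.
\item\label{k:zero} \textup{\cite{BK,Brendle}} For a body of genus zero, the hypothesis of \ref{k:unique} holds for every $T$.
\item\label{k:loops} \textup{\cite{W95}} Every loop in the spacetime complement of a compact level set flow is homologous in this complement to a loop at the initial time.
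\end{enumerate}
\end{theorem}

In the situation of \ref{k:unique} we call the body \emph{tame until time $T$}.
We call the last four flows in \ref{k:ancient} \emph{convex}.
Each of them is rotationally symmetric about some axis.
A convex flow is \emph{inward} if $\Omega_t$ is the convex side, and \emph{outward} if the complement of $\Omega_t$ is the convex side.

We will also use a standard regularity statement.
Let an integral varifold with entropy less than $2$ be stationary for $F$ and be a boundary modulo two.
Each of its tangent cones is the cone over a geodesic net with an even number of arcs at every vertex.
The entropy bound excludes vertices and multiplicity, so the cone is a plane.
By Allard's theorem the varifold is empty or a smooth self-shrinker of multiplicity one.
Consequently, a nonempty tangent flow with entropy less than $\Lambda$, taken at a point or at $t=-\infty$, is a plane, a sphere or a cylinder.
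In particular,
\begin{equation}\label{eq:ancient}
\text{Theorem \ref{thm:known}\,\ref{k:ancient} applies to every ancient flow with entropy less than $\Lambda$.}
\end{equation}

\subsection{Compactness}

\begin{lemma}\label{lem:compact}
Let $\Sigma_j$ be self-shrinkers with $\sup_jF(\Sigma_j)<2$.
A subsequence converges locally smoothly with multiplicity one to a self-shrinker $\Sigma$ of finite topology, and $F(\Sigma_j)\to F(\Sigma)$.
For large $j$ in this subsequence, $\Sigma_j$ has the same genus as $\Sigma$ and at most as many ends.
\end{lemma}

\begin{proof}
The convergence follows from the regularity statement above and from the uniform bound on area ratios.
We claim that there is $R>0$ such that, for large $j$, every critical point of $|x|$ on $\Sigma_j\setminus B_R$ is a nondegenerate local maximum.

Consider critical points $x_j\in\Sigma_j$ with $R_j:=|x_j|\to\infty$ and $y_j:=x_j/R_j\to y$.
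Any tangent flow of $\sqrt{-t}\,\Sigma$ at $(y,0)$ is invariant under translations along $y$.
It is therefore empty, a plane or a cylinder, so the Gaussian density at $(y,0)$ is at most $\lc$.
Magnify the flows $\sqrt{-t}\,\Sigma_j$ by the factor $R_j^2$ around $(y_j,-R_j^{-2})$.
By the monotonicity formula, a subsequence converges to an ancient flow with entropy at most $\lc$.
This flow contains the origin and translates with velocity $-y/2$.
By Theorem~\ref{thm:known}\,\ref{k:ancient} it is a bowl or a plane parallel to $y$, so the convergence is smooth.
Its normal at the origin is $\pm y$, so the origin is the tip of a bowl which opens in the direction $-y$.
Hence $x_j$ is a nondegenerate local maximum for large $j$, which proves the claim.

By Morse theory, the components of $\Sigma_j\setminus B_R$ are discs and half-open annuli whenever $R$ is large and $\partial B_R$ is transversal to $\Sigma_j$.
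Applying the claim to a constant sequence gives the same for $\Sigma$, and for $\Sigma$ the discs disappear when $R$ is increased.
The lemma follows from smooth convergence in $B_R$.
\end{proof}

Lemma~\ref{lem:compact} shows that $\Lambda$ is attained by a self-shrinker of finite positive genus, and Theorem~\ref{thm:known}\,\ref{k:ancient} then gives $\Lambda>\lc$.
The ends of a minimiser are described by the next result.

\begin{theorem}[L.~Wang \cite{Wang}, Sun and Z.~Wang {\cite[Appendix A]{SW}}]\label{thm:ends}
A self-shrinker of finite genus has finitely many ends.
Each end either converges smoothly to a regular cone under blow-down, or converges smoothly to a cylinder of radius $\sqrt2$ under translation along a ray from the origin.
In particular, the curvature is bounded.
\end{theorem}

If the entropy is less than $2$, then the cones and rays belonging to different ends meet only at the origin.
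Indeed, a common point $y\ne0$ would give Gaussian density at least $2$ at $(y,0)$.

\subsection{Blow-ups below the threshold}

\begin{lemma}\label{lem:blowup}
Let flows $\M_j$ with uniformly bounded area in unit balls converge to $\M$.
Let $P$ be a spacetime point after the initial time at which $\M$ has Gaussian density less than $\Lambda$, and let $P_j\to P$ and $r_j\to0$.
Then any limit of the flows $\M_j$, magnified by $1/r_j$ around $P_j$, is empty, a static plane or convex.
If it is inward (respectively outward), then $P$ is singular and all tangent flows at $P$ are inward (respectively outward).
\end{lemma}

\begin{proof}
By monotonicity, the entropy of the limit is at most the density at $P$.
The first statement therefore follows from \eqref{eq:ancient}.

Call a flow \emph{curved} if its support contains the origin and if the closed unit parabolic ball contains a singular point or a point with $|A|\geq1$.
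This property is preserved under limits and under dilations by factors less than one.
The curved convex flows form two disjoint compact sets, the inward ones and the outward ones.
Fix disjoint closed neighbourhoods of these sets.

Suppose that the limit is convex.
After moving $P_j$ by a parabolic distance $O(r_j)$ and multiplying $r_j$ by a constant, we may assume that the magnified flows are curved.
By the first statement, there is $r_*>0$ such that for large $j$ and all $r\in[r_j,r_*]$, the magnification of $\M_j$ by $1/r$ around $P_j$ lies in one of the two neighbourhoods.
It depends continuously on $r$, so it always lies in the same one.
We conclude by letting $j\to\infty$ and then $r\to0$.
\end{proof}

Accordingly, every singular point of density less than $\Lambda$ is either \emph{inward} or \emph{outward}, and the type is preserved when such points converge to a point of density less than $\Lambda$.

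\section{Counting inward singularities}\label{sec:count}

\subsection{Construction of the count}

Singularities may be degenerate, so we count them after smoothing.
For $w\in C^2(\R^3)$ let $m(w)$ be the middle eigenvalue of $\nabla^2w$.
Consider the functions with finite $C^2$-norm which tend to $-1$ at infinity.
Let $\NN$ be the open subset of those for which $w$, $\nabla w$ and $m(w)$ have no common zero.

Let $\{w_\sigma\}_{\sigma\in[0,1]}$ be a continuous path in $\NN$.
We assume that it is a loop, or that $0$ is a regular value of $w_0$ and $w_1$.
The zeros of the map
\[
(\sigma,x)\mapsto(w_\sigma(x),\nabla w_\sigma(x))\in\R^4
\]
form two compact sets, one in $\{m<0\}$ and one in $\{m>0\}$.
We define $-I$ and $-O$ to be the Brouwer degrees of this map over $0$ on $\{m<0\}$ and $\{m>0\}$, respectively.
Both are additive under concatenation.
They are invariant under homotopies in $\NN$ of loops, and of paths with regular endpoints.

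For a generic smooth path, the Jacobian at each zero is $\partial_\sigma w\det\nabla^2w\neq0$.
At such a zero the set $\{w_\sigma\geq0\}$ gains or loses a handle, whose index is the number of positive eigenvalues of $\nabla^2w$.
The Euler characteristic thus jumps by minus the sign of the Jacobian.
By approximation, every path with regular endpoints satisfies
\begin{equation}\label{eq:euler}
I+O=\chi(\{w_1\geq0\})-\chi(\{w_0\geq0\}).
\end{equation}

Given $\Omega\subset\R^3$, let $\sgn_\Omega$ equal $1$ on $\Omega$ and $-1$ elsewhere, and let $w_r[\Omega]:=e^{r^2\Delta}\sgn_\Omega$.

\begin{lemma}\label{lem:convex}
Let $\Omega$ be a time slice of an ancient flow with entropy less than $\Lambda$.
If $w=w_1[\Omega]$ and $\nabla w$ vanish at some point, then the flow is convex.
At this point, $m(w)<0$ if the flow is inward and $m(w)>0$ if it is outward.
\end{lemma}

\begin{proof}
There is no such point if $\Omega$ is empty, all of $\R^3$ or a half-space.
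By \eqref{eq:ancient} and passing to the complement, we may assume that the flow is inward and that the point is the origin.
Let $v$ be a unit vector orthogonal to the axis of symmetry.
Let $h(s)$ be the Gaussian measure of $\{y\in v^\perp\mid y+sv\in\Omega\}$.
The function $h$ has positive integral, tends to zero as $|s|\to\infty$, and is log-concave by Pr\'ekopa's theorem.
Thus it increases up to some $s_0$ and decreases afterwards.
With a constant $c>0$ we have
\[
\partial_vw(0)=c\int e^{-s^2/4}\,dh(s),\qquad\partial_v^2w(0)=\frac c2\int s\,e^{-s^2/4}\,dh(s).
\]
The first integral vanishes, so we may replace the factor $s$ by $s-s_0$ in the second one.
This gives $\partial_v^2w(0)<0$.
Hence $\nabla^2w(0)$ is negative definite on a plane.
\end{proof}

\begin{definition}
Fix $T>0$.
A path of sets $\Gamma=\{\Omega^\sigma\}$ is \emph{admissible} if it is a finite concatenation of
\begin{enumerate}[label=(\roman*),nosep]
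\item smooth isotopies of bodies, all of which are tame until time $T$;
\item \emph{flow segments} $\{\Omega_t\}_{t\in[0,\tau]}$, traversed in either direction, where $\Omega_0$ is a body which is tame until time $T+\tau$ and whose flow is smooth at time $\tau$.
\end{enumerate}
\end{definition}

Each member of an admissible path has an evolution $\Omega^\sigma_t$ for $t\in[0,T]$.
By uniqueness and compactness of flows, it depends continuously on $(\sigma,t)$ in $L^1$.

\begin{lemma}\label{lem:count}
Let $\Gamma$ be admissible.
For all sufficiently small $r$ we have $w_r[\Omega^\sigma_t]\in\NN$ for all $\sigma$ and all $t\in[0,T]$.
Hence the number $I(\Gamma):=I(\sigma\mapsto w_r[\Omega^\sigma])$ is independent of small $r$.
Moreover,
\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item $I=0$ for isotopies and for flow segments without inward singularities;
\item $I=\chi(\overline{\Omega_\tau})-\chi(\overline{\Omega_0})$ for forward flow segments without outward singularities.
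\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the first statement fails at points $(x_j,\sigma_j,t_j)$ and scales $r_j\to0$.
These points subconverge, and the limit lies after the initial time of the corresponding flow, because the flows are uniformly smooth for a short time.
Blowing up by Lemma~\ref{lem:blowup}, the sets converge in $L^1_{\mathrm{loc}}$, so their smoothings converge in $C^2_{\mathrm{loc}}$.
This contradicts Lemma~\ref{lem:convex}.

For a body $\Omega$ and small $r$, zero is a regular value of $w_r[\Omega]$ and $\{w_r[\Omega]\geq0\}$ is isotopic to $\overline\Omega$.
This holds uniformly along isotopies, which therefore have $I=O=0$.
Finally, consider a flow segment without inward singularities.
The same blow-up argument, now with the last statement of Lemma~\ref{lem:blowup}, shows that for small $r$ the map $(w_r,\nabla w_r)$ has no zero with $m<0$.
Thus $I=0$.
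Likewise $O=0$ if there are no outward singularities, and (ii) follows from \eqref{eq:euler}.
\end{proof}

Let $b_0$ denote the number of connected components.
We say that an admissible path has \emph{genus zero} if the bodies in its isotopies and at the ends of its flow segments have genus zero.

\begin{lemma}\label{lem:zero}
An admissible path $\Gamma$ of genus zero from $\Omega'$ to $\Omega''$ satisfies $I(\Gamma)=b_0(\Omega'')-b_0(\Omega')$.
\end{lemma}

\begin{proof}
A body $\Omega$ of genus zero is tame for all time.
Let $I_\infty(\Omega)$ be the value of $I$ on its flow up to a time after extinction.
By Lemma~\ref{lem:count} with large $T$ and homotopy invariance, $I_\infty$ is constant along isotopies.
By Alexander's theorem we may therefore assume that $\partial\Omega$ consists of round spheres with distinct radii.
They vanish one at a time, and each lowers the Euler characteristic by one.
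The inward ones are the outer boundaries of the components of $\Omega$.
Hence $I_\infty(\Omega)=-b_0(\Omega)$.
A flow segment has $I=I_\infty(\Omega_0)-I_\infty(\Omega_\tau)$, and the statement follows by additivity.
\end{proof}

\subsection{Paths near a cone}

Let $C$ be the cone over finitely many disjoint smooth simple closed curves in $\mathbb S^2$.
We allow $C=\emptyset$.
Close up $C\cap B_1$ by disjoint smooth discs in $B_2\setminus B_1$.
The resulting surface $\hat C$ is smooth away from the origin and bounds an open set $\hat\Omega\subset B_2$.
For the rest of this section we fix $\hat C$ and numbers $T>0$ and $\Lambda'\in(\lc,\Lambda)$ such that
\begin{equation}\label{eq:cone}
\sup\{F_{x,r}(\hat C)\mid x\in\R^3,\ r^2\leq2T\}<\Lambda'.
\end{equation}
A set $\Omega\subset B_3$ is called \emph{$\eta$-close} if
\[
\|\sgn_\Omega-\sgn_{\hat\Omega}\|_{L^1}\leq\eta,\qquad\Per(\Omega)\leq\Per(\hat\Omega)+\eta.
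\]

\begin{lemma}\label{lem:join}
For every $\eta>0$ there exists $\eta'>0$ with the following property.
Consider two $\eta'$-close bodies of genus zero whose boundaries outside $B_{\eta'}$ are normal graphs over $\hat C$ with $C^1$-norm at most $\eta'^2$.
Then they are joined by an admissible path of genus zero which consists of $\eta$-close sets.
\end{lemma}

\begin{proof}
Tameness is automatic by Theorem~\ref{thm:known}\,\ref{k:zero}.
We join each of the two bodies to the same third body.
Cutting off the graph function, we first isotope the boundary to a surface which agrees with $\hat C$ outside $B_{2\eta'}$.
If $\eta'$ is small, this isotopy is $\eta/2$-close.

Now compress the surface along the circles $C\cap\partial B_{3\eta'}$, innermost first, using discs in this sphere.
This splits off finitely many spheres contained in $B_{3\eta'}$, which we delete.
The remaining surface does not depend on the given body.
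Each of these operations turns a surface $S$ into a surface $S^*$, and each is the limit of an isotopy $\{S_a\}_{a\in(0,1]}$ of $S=S_1$.
In this isotopy a tube becomes thin, or the spheres shrink to the origin, as $a\to0$.
We take the isotopy to be supported in $B_{4\eta'}$, with $S_a\to S^*$ as Radon measures.

All these surfaces have bounded area and are conical in $B_1\setminus B_{4\eta'}$.
We may contract their parts in $B_{4\eta'}$ by a common factor $\kappa\leq1$ and fill in the rest with $C$.
This is an isotopy which multiplies the excess of area over $\hat C$ by $\kappa^2$.
We may therefore assume that all of them bound $\eta/2$-close bodies.

It remains to pass from $S_a$ to $S^*$.
As $a\to0$, the flows starting from $S_a$ converge to the flow starting from $S^*$.
At a small fixed time $t>0$ the convergence $S_a(t)\to S^*(t)$ is smooth.
For small $a$ we thus follow the flow segment from $S_a$ to $S_a(t)$, and then small isotopies to $S^*(t)$ and back to $S^*$.
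The flow decreases area, so this path is $\eta$-close if $t$ and $a$ are small.
\end{proof}

The next statement is the main step of the proof.
It makes no assumption on the genus.

\begin{proposition}\label{prop:loop}
There exists $\eta>0$ such that $I(\Gamma)=0$ for every admissible loop $\Gamma$ of $\eta$-close sets.
\end{proposition}

We first recall the properties of the Allen--Cahn equation
\begin{equation}\label{eq:AC}
\partial_tu=\Delta u+2\eps^{-2}u(1-u^2)
\end{equation}
which enter the proof.
A \emph{state} is the constant $-1$ or a function $u=\tanh(d/\eps)$, where $d$ is $1$-Lipschitz and $d(x)\leq3-|x|$.
If $d$ is the signed distance to the boundary of $U\subset B_3$, positive in $U$, then we write $u_U$ for this state.
The energy measure of $u$ is
\[
\mu_u:=\tfrac38\bigl(\eps|\nabla u|^2+\eps^{-1}(1-u^2)^2\bigr)\,dx .
\]
Let $E(u)$ be its total mass, and define $F_{x,r}(u)$ by using $\mu_u$ in place of the area measure.
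As $\eps\to0$, the energy is lower semicontinuous with respect to perimeter under $L^1$-convergence, also on open subsets.
Moreover, $E(u_U)\to\Per(U)$ if $U$ is a body or $U=\hat\Omega$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} \cite{Ilm93} Equation \eqref{eq:AC} defines a continuous, order-preserving semiflow on states.
The energy does not increase, and $F_{x,r}(u(t))\leq F_{x,\sqrt{r^2+t}}(u(0))$.
\item\label{A2} \cite{Ilm93,Ton,TT} As $\eps\to0$, rescalings of such solutions with bounded Gaussian energies subconverge to an integral Brakke flow.
The functions converge in $L^1_{\mathrm{loc}}$, locally uniformly in time, to $\sgn_{\Omega_t}$.
For almost every $t$ the multiplicity is odd precisely on the reduced boundary of $\Omega_t$.
\item\label{A3} \cite{ESS,BSS} Let $U$ be a body.
If the initial states converge to $\sgn_U$ locally uniformly away from $\partial U$, then the solutions converge locally uniformly to $\pm1$ on the two sides of the level set flow of $\partial U$.
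\end{enumerate}
The limit in \ref{A2} is unit-regular.
Indeed, at a point of density one every tangent flow is a plane for negative times.
This plane cannot vanish, because it separates the two phases.
Hence Brakke's regularity theorem \cite{KT} applies, and the limit is a flow in our sense.

\begin{proof}[Proof of Proposition \ref{prop:loop}]
We consider states satisfying
\begin{equation}\label{eq:low}
F_{x,r}(u)\leq\Lambda'\qquad\text{for all $x\in\R^3$ and $T/2\leq r^2\leq2T$.}
\end{equation}
This condition says nothing about small scales.

\emph{Claim 1.} There exists $r_*>0$ such that \eqref{eq:low} implies $e^{r^2\Delta}u(T)\in\NN$ whenever $r\leq r_*$ and $\eps\leq r_*r$.

\begin{proof}[Proof of Claim 1]
Otherwise there are counterexamples with $r_j\to0$ and $\eps_j/r_j\to0$, for which the condition defining $\NN$ fails at points $x_j$.
Magnify them by $1/r_j$ around $(x_j,T)$.
By \ref{A1} and \ref{A2}, a subsequence converges to an ancient flow with entropy at most $\Lambda'$.
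Its slice at time zero contradicts Lemma~\ref{lem:convex}.
\end{proof}

We interpolate between states by taking maxima and minima, denoted by $\vee$ and $\wedge$ (compare \cite{Dey}).
Let $U$ be a body in $B_3$ or $U=\hat\Omega$, and let $v=u_U$.
Choose $x_0\in B_1$ such that no sphere around $x_0$ meets $\partial U$ in a set of positive area.
For $a\in[-\infty,4]$ let $p_a:=\tanh((a-|x-x_0|)/\eps)$.
Then $p_{-\infty}=-1$, and $p_4$ lies above every state.
The \emph{interpolation} from a state $u$ to $v$ consists of the two paths
\[
u\vee(v\wedge p_a)\quad(a\text{ from }-\infty\text{ to }4),\qquad\quad(u\vee v)\wedge(v\vee p_a)\quad(a\text{ from }4\text{ to }-\infty).
\]
These are states between $u\wedge v$ and $u\vee v$, and they depend continuously on $(u,a)$ in the supremum norm.

\emph{Claim 2.} If $\eps_j\to0$ and $u_j-\sgn_U\to0$ in $L^1$, then the energy along the interpolation from $u_j$ to $u_U$ is at most $E(u_j)+o(1)$.

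\begin{proof}[Proof of Claim 2]
We use the identity $E(f\vee h)+E(f\wedge h)=E(f)+E(h)$.
Let $a_j\to a$, write $p=p_{a_j}$, and let $B$ be the ball of radius $a$ around $x_0$, which is empty for $a\leq0$.
By the choice of $x_0$,
\[
E(v\wedge p)+E(v\vee p)\to\Per(U)+\Per(B)=\Per(U\cap B)+\Per(U\cup B).
\]
Lower semicontinuity then gives $E(v\wedge p)\to\Per(U\cap B)$ and $E(v\vee p)\to\Per(U\cup B)$.
The functions $u_j\wedge v\wedge p$ and $u_j\vee v\vee p$ converge in $L^1$ to the signs of the same two sets.
Using lower semicontinuity again, we obtain
\begin{align*}
E(u_j\vee(v\wedge p))&=E(u_j)+E(v\wedge p)-E(u_j\wedge v\wedge p)\leq E(u_j)+o(1),\\
E((u_j\vee v)\wedge(v\vee p))&=E(u_j\vee v)+E(v\vee p)-E(u_j\vee v\vee p)\leq E(u_j\vee v)+o(1).
\end{align*}
The first line with $a=4$ bounds $E(u_j\vee v)$.
\end{proof}

We call a state \emph{$\eta$-close} if $\|u-\sgn_{\hat\Omega}\|_{L^1}\leq\eta$ and $E(u)\leq\Per(\hat\Omega)+\eta$.

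\emph{Claim 3.} There exists $\eta>0$ such that, for $\eps\leq\eta$, condition \eqref{eq:low} holds along the interpolation from any $2\eta$-close state to $u_{\hat\Omega}$.

\begin{proof}[Proof of Claim 3]
Take states $\tilde u_j$ on such interpolations with $\eta_j\to0$.
They converge to $\sgn_{\hat\Omega}$ in $L^1$, and $\limsup E(\tilde u_j)\leq\Per(\hat\Omega)$ by Claim 2.
By lower semicontinuity, their energy measures converge to the area measure of $\hat C$ without loss of mass.
Therefore $F_{x,r}(\tilde u_j)\to F_{x,r}(\hat C)$ uniformly in the range of \eqref{eq:low}, and the claim follows from \eqref{eq:cone}.
\end{proof}

\emph{Conclusion.}
Let $\Gamma=\{\Omega^\sigma\}$ be an admissible loop of $\eta$-close sets, and fix $r\leq r_*$ so small that Lemma~\ref{lem:count} applies.
The flow up to time $T$ is a homotopy in $\NN$, so
\[
I(\Gamma)=I(\sigma\mapsto w_r[\Omega^\sigma_T]).
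\]
We approximate $\Gamma$ by a loop of states $u^\sigma$.
Along isotopies we take $u_{\Omega^\sigma}$.
For a flow segment $\{\Omega_t\}_{t\in[0,\tau]}$ we take the solution $\{u(t)\}_{t\in[0,\tau]}$ of \eqref{eq:AC} starting from $u_{\Omega_0}$, followed by the interpolation from $u(\tau)$ to $u_{\Omega_\tau}$.
We parametrise $\Gamma$ so that it is constant during this interpolation.

By \ref{A1}, \ref{A3} and Claim 2, all $u^\sigma$ are $2\eta$-close when $\eps$ is small.
By Claim 3, interpolation to $u_{\hat\Omega}$ contracts this loop through states satisfying \eqref{eq:low}.
By Claim 1, the loop $\sigma\mapsto e^{r^2\Delta}u^\sigma(T)$ is therefore contractible in $\NN$.

The states interpolating between $u(\tau)$ and $u_{\Omega_\tau}$ lie between their minimum and their maximum.
Hence they converge to $\sgn_{\Omega_\tau}$ locally uniformly away from $\partial\Omega_\tau$.
Thus \ref{A3} applies along any sequence $\eps_j\to0$, $\sigma_j\to\sigma$.
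Since the level set flows involved have measure zero at every time, we obtain
\[
e^{r^2\Delta}u^\sigma(T)\to w_r[\Omega^\sigma_T]\quad\text{in $C^2$, uniformly in $\sigma$, as $\eps\to0$.}
\]
The set $\NN$ is open, so the limit loop is contractible in $\NN$ as well, and $I(\Gamma)=0$.
\end{proof}

\section{Determining the index and the genus}\label{sec:index}

\subsection{Lower bound for the index}

Let $\Sigma$ be a self-shrinker of finite positive genus.
In this subsection all integrals and norms are taken with the weight $e^{-|x|^2/4}$.
The curvature is bounded by Theorem~\ref{thm:ends}, and the embedding $H^1\subset L^2$ is compact because $\int|x|^2u^2$ is bounded by a multiple of $\|u\|_{H^1}^2$.
Hence $-L$ has discrete spectrum, and the index is the number of its negative eigenvalues.
By \cite[Theorem 5.2]{CM},
\begin{equation}\label{eq:eigen}
LH=H,\qquad L\nu_i=\tfrac12\nu_i\quad(i=1,2,3).
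\end{equation}
Since $\Sigma$ is neither a plane nor a cylinder, it does not split off a line and $H\not\equiv0$.
So these four eigenfunctions are linearly independent.

\begin{proof}[Proof of Theorem \ref{thm:index}]
The first Betti number of $\Sigma$ is $b_1=2g+\max\{e-1,0\}$.
By Theorem~\ref{thm:ends}, every class in $H^1(\Sigma;\R)$ has a bounded closed representative, equal to a multiple of an angular form on each end.
Subtract its $L^2$-projection onto the closure of $dC_c^\infty(\Sigma)$.
This does not change the periods.
We obtain a $b_1$-dimensional space $\mathcal W$ of smooth $L^2$-forms with $d\omega=0=d^*\omega$, where $d^*$ is the weighted adjoint of $d$.

Given a one-form $\omega$, let $X=(X_1,X_2,X_3)$ be the tangent vector field obtained by rotating its dual by a right angle.
In dimension two, $|AX|^2=|A|^2|\omega|^2-|A\omega|^2$.
The Gauss equation and $H=\frac12\langle x,\nu\rangle$ show that the Bakry--\'Emery Ricci tensor of $\Sigma$ is $\frac12\mathrm{Id}-A^2$.
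If $\omega$ has compact support, the weighted Bochner formula therefore gives
\begin{align*}
\sum_iQ(X_i)&=\int|\nabla\omega|^2+|AX|^2-\bigl(|A|^2+\tfrac12\bigr)|\omega|^2\\
&=\int|\nabla\omega|^2-|A\omega|^2-\tfrac12|\omega|^2=\int|d\omega|^2+|d^*\omega|^2-|\omega|^2.
\end{align*}
Using cutoff functions, we conclude that every $\omega\in\mathcal W$ satisfies $X_i\in H^1$ and
\begin{equation}\label{eq:trace}
\sum_i\bigl(Q(X_i)+\|X_i\|_{L^2}^2\bigr)=0.
\end{equation}

Let $\mathcal V$ be the orthogonal complement of $H$ in the sum of the eigenspaces of $-L$ with eigenvalue at most $-1$.
By \eqref{eq:eigen} we have $\dim\mathcal V\leq\ind(\Sigma)-4$.
Suppose that $b_1>3\dim\mathcal V$.
Then there exists $0\neq\omega\in\mathcal W$ such that $X_1,X_2,X_3$ are orthogonal to $\mathcal V$.
Each summand in \eqref{eq:trace} is now nonnegative, and it vanishes only if $X_i$ is a multiple of $H$.
Hence $X=Hv$ for some $v\in\R^3\setminus\{0\}$.
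Since $X$ is tangent, $H\langle v,\nu\rangle\equiv0$.
By analyticity one of the two factors vanishes identically, which is a contradiction.
Thus $b_1\leq3(\ind(\Sigma)-4)$.
\end{proof}

\subsection{Upper bound for the index}

\begin{proposition}\label{prop:five}
Every self-shrinker $\Sigma$ with $F(\Sigma)=\Lambda$ has index at most five.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compact}, $\Sigma$ has finite genus $g$, and $g\geq1$ because $\Lambda>\lc$.
Suppose that $\ind(\Sigma)\geq6$.
Given one of the two components $U$ of $\R^3\setminus\Sigma$, we say that a compactly supported normal graph over $\Sigma$ is \emph{pushed into $U$} if it lies in $\overline U$ and satisfies $H\geq\frac12\langle x,\nu\rangle$.
Here $\nu$ points out of the perturbed region $U$.

\emph{Claim 1.} There is a smooth path $\{\Sigma_s\}_{s\in[0,\pi]}$ of normal graphs over $\Sigma$, all equal to $\Sigma$ outside a fixed ball, such that $\sup_s\lambda(\Sigma_s)<\Lambda$ and such that $\Sigma_0$ and $\Sigma_\pi$ are pushed into opposite sides.

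\begin{proof}[Proof of Claim 1]
Let $\rho>0$ be the first eigenfunction of $-L$.
The mean curvature changes sign by \cite[Theorem 0.17]{CM}, so the first eigenvalue is less than $-1$.
By assumption there is a further eigenfunction $\psi$ with negative eigenvalue which is orthogonal to $\rho,H,\nu_1,\nu_2,\nu_3$.
Then $Q$ is negative definite on the span of these six functions.
This remains true if we replace $\rho$ and $\psi$ by sufficiently good $H^1$-approximations $\phi,\tilde\psi\in C_c^\infty(\Sigma)$.

We can arrange that, for some $c>0$,
\begin{equation}\label{eq:sub}
\phi\geq0,\qquad L\phi\geq c\,(\phi+|\nabla\phi|).
\end{equation}
To see this, let $f$ be the first Dirichlet eigenfunction of a large smooth connected domain.
Then $f$ is close to $\rho$, we have $Lf>0$ in the domain, and $\nabla f\neq0$ on its boundary.
Extend $f$ smoothly by negative values, constant outside a compact set.
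Let $\beta$ be the smooth function with $\beta(y)=0$ for $y\leq-1$ and $\beta(y)=y$ for $y\geq1$, whose second derivative on $(-1,1)$ is a multiple of $e^{-1/(1-y^2)}$.
Then $\beta\geq y\beta'$, and $\beta+\beta'$ is bounded by a multiple of $\beta''$ on $[-1,\frac12]$.
For small $b>0$, the function $\phi:=b\,\beta(f/b)$ is $H^1$-close to $\max\{f,0\}$ and satisfies
\[
L\phi\geq\beta'(f/b)\,Lf+b^{-1}\beta''(f/b)\,|\nabla f|^2 .
\]
The last term dominates on $\{-b\leq f\leq b/2\}$.
The first term is positive on the compact set $\{f\geq b/2\}$.
This proves \eqref{eq:sub}.

Let $\Sigma_s$ be the normal graph of $\alpha\phi_s$, where $\phi_s=\phi\cos s+\tilde\psi\sin s$ and $\alpha>0$ is small.
On the graph of $\pm\alpha\phi$, with the normal continued from $\Sigma$, the quantity $H-\frac12\langle x,\nu\rangle$ equals $\mp\alpha L\phi+O(\alpha^2)(\phi+|\nabla\phi|)$, because the equation is quasilinear.
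By \eqref{eq:sub}, the two endpoints are pushed into opposite sides.

The function $(\alpha,x,r)\mapsto F_{x,r}(\Sigma_s)$ has a critical point at $(0,0,1)$.
Up to a positive factor, its Hessian is the restriction of $Q$ to the span of $\phi_s,H,\nu_1,\nu_2,\nu_3$ \cite[Theorem 4.14]{CM}.
It is negative definite uniformly in $s$.
So $F_{x,r}(\Sigma_s)\leq\Lambda-c'\alpha^2$ for some $c'>0$ and all $(x,r)$ in a fixed neighbourhood of $(0,1)$.
Outside this neighbourhood, $\sup F_{x,r}(\Sigma)<\Lambda$ by \cite[Lemma 7.10]{CM}.
Since $F_{x,r}(\Sigma_s)\to F_{x,r}(\Sigma)$ uniformly in $(s,x,r)$ as $\alpha\to0$, the claim follows.
\end{proof}

Fix $\Lambda'<\Lambda$ larger than both $\lc$ and $\sup_s\lambda(\Sigma_s)$.
For each large $j\in\mathbb N$ we now close up the surfaces $\Sigma_s$ without changing them in $B_j$.

First we open the cylindrical ends slightly.
In cylindrical coordinates around its axis, such an end is given by a radius $q(z,\vartheta)$ which converges smoothly to $\sqrt2$ as $z\to\infty$.
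We replace $q$ by
\[
\bigl(1-\zeta(z/j)\bigr)\,q+\zeta(z/j)\bigl(\sqrt2+z/j^2\bigr),
\]
where $\zeta$ is a cutoff function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.
By the remark after Theorem~\ref{thm:ends}, the resulting surfaces $\Sigma_s^j$ are embedded for large $j$.
They are smoothly asymptotic to a regular cone $C_j$, which is independent of $s$ and is empty if $\Sigma$ is compact.

\emph{Claim 2.} If $j$ is large, then $\lambda(C_j)\leq\sup_s\lambda(\Sigma^j_s)<\Lambda'$.

\begin{proof}[Proof of Claim 2]
The first inequality follows by blowing down.
For the second one, note that the area ratios of $\Sigma_s^j$ are uniformly bounded.
Consider any centres $x_j$ and scales $r_j$, and pass to a subsequence.
If both are bounded, then the modified parts contribute $o(1)$ to $F_{x_j,r_j}$.
The same is true if $r_j\to\infty$ and $|x_j|/r_j$ is bounded, because these parts have area $O(R+R^2/j^2)$ in $B_R$.
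In the remaining case $|x_j|\to\infty$ and $|x_j|/r_j\to\infty$.
Then the surfaces $(\Sigma_s^j-x_j)/r_j$ subconverge as measures to a plane, a round cylinder or zero, so $\limsup F_{x_j,r_j}\leq\lc$.
\end{proof}

Close up $C_j$ to a surface $\hat C_j$ as in Section~\ref{sec:count}.
For small $\kappa>0$, let $S_s^j$ be the closed surface which agrees with $\kappa\Sigma^j_s$ in $B_{1/4}$ and with $\hat C_j$ outside $B_{1/2}$, obtained by cutting off the graph function over $C_j$.
It is connected and has genus $g$.
Let $\Omega^{j,s}$ be the body which it bounds.
As $\kappa\to0$, the surfaces $S^j_s$ converge to $\hat C_j$ as measures, and smoothly away from the origin.
Hence there exists $T=T_j>0$ such that \eqref{eq:cone} holds and such that, for all small $\kappa$,
\[
F_{x,r}(S^j_s)\leq\Lambda'\qquad\text{for all $s$, all $x$ and all $r^2\leq2T$.}
\]
Here we use Claim 2 for $|x|\leq\frac18$ and smoothness for $|x|\geq\frac18$.
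By monotonicity, the flows have Gaussian densities at most $\Lambda'$ until time $2T$, so every $\Omega^{j,s}$ is tame until time $2T$.

Let $\eta_j$ be given by Proposition~\ref{prop:loop} for $\hat C_j$, and let $\eta_j'\leq\eta_j$ be given by Lemma~\ref{lem:join}.
We fix $\kappa=\kappa_j$ so small that $\kappa^2\leq T/j$ and the following two properties hold.
\begin{enumerate}[label=(\alph*)]
\item\label{close} For all $s$ and all $t\leq\kappa^2$, the set $\Omega^{j,s}_t$ is $\eta_j'$-close and satisfies the graph condition of Lemma~\ref{lem:join}.
\item\label{far} The surfaces $\kappa^{-1}S^j_s$ agree with $\Sigma_s$ in $B_j$ and have bounded geometry, uniformly in $j$.
Translated by any divergent sequence of points, they subconverge smoothly as $j\to\infty$ to the empty set, a plane, or a round cylinder of radius at least $\sqrt2$.
\end{enumerate}
Property \ref{close} follows from the decrease of area, the H\"older continuity in $L^1$, and pseudolocality away from the origin.
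Property \ref{far} holds by construction.

Passing to a subsequence, we may assume that the bodies $\Omega^{j,s}$ always correspond to the same side of $\Sigma$.
Reversing the path if necessary, we may also assume that $\Sigma_0$ is pushed into this side.

We treat the two endpoints together.
Let $\M_j$ be the flow of $\kappa^{-1}\Omega^{j,0}$, or the flow of the complement of $\kappa^{-1}\Omega^{j,\pi}$, started at time $-1$.
A subsequence converges to a flow $\M$ with sets $\Omega_t$ and entropy at most $\Lambda'$.
Its initial surface is pushed into a side $U$ of $\Sigma$, and $\Omega_{-1}\subset U$.
By \ref{far} and local regularity, these flows are uniformly smooth for a short time.
The limits listed in \ref{far} remain smooth for $t<0$.
Therefore, for each $\theta>0$ there exists a ball such that
\begin{equation}\label{eq:outside}
\begin{gathered}
\text{outside this ball, $\M$ and $\M_j$ for large $j$ are smooth}\\
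\text{with uniformly bounded curvature during $[-1,-\theta]$.}
\end{gathered}
\end{equation}

\emph{Claim 3.} For $t<0$, the flow $\M$ has no outward singularities and is supported in $\sqrt{-t}\,\overline U$.
Its support does not contain $(0,0)$.

\begin{proof}[Proof of Claim 3]
On the regular part of $\M$, with $\nu$ pointing out of $\Omega_t$, the function $Z:=-2tH-\langle x,\nu\rangle$ satisfies
\[
(\partial_t-\Delta)Z=|A|^2Z,
\]
and $Z\geq0$ at $t=-1$.
Suppose that there are no outward singularities up to and including a time $t_1<0$.
Let regular points converge to a singular point during this interval, and blow up at their regularity scales.
By Lemma~\ref{lem:blowup} the limit is an inward convex flow, on which $H>0$.
Hence $Z\to+\infty$ at the singular set.
Together with \eqref{eq:outside}, this shows that $|A|^2$ is less than some constant $K$ on $\{Z\leq0\}$, and that $Z$ grows at most linearly at infinity.
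For $a>0$, the function
\[
e^{-Kt}Z+a\,(|x|^2+4t+5)
\]
is positive initially, near the singular set and near infinity.
At a zero of this function we would have $Z<0$, so it would be a strict supersolution of the heat equation there.
It therefore has no first zero, and $Z\geq0$ up to time $t_1$.

If there were an outward singularity at a negative time, then by Lemma~\ref{lem:blowup} and \eqref{eq:outside} there would be an earliest one.
Its tangent flow provides earlier regular points with $Z\to-\infty$, which is impossible.
Thus there is none, and $Z\geq0$ for all $t<0$.

The inequality $Z\geq0$ says that the regular boundary of $\Omega_t/\sqrt{-t}$ moves inwards.
For almost every $y\in\R^3$, the curve $t\mapsto(\sqrt{-t}\,y,t)$ misses the singular set, which has parabolic dimension at most one \cite{W97}.
By Sard's theorem, almost every such curve is also transversal to the regular part.
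These curves can leave $\Omega_t$ but cannot enter it.
Since $\Omega_{-1}\subset U$, the support lies in $\sqrt{-t}\,\overline U$.

If $(0,0)$ belonged to the support, then a tangent flow at this point would give a self-shrinking plane, sphere or cylinder contained in $\overline U$.
It would touch $\Sigma$, because any two self-shrinkers intersect.
By the strong maximum principle it would equal $\Sigma$, contradicting $g\geq1$.
\end{proof}

Choose $R$ so large that the perturbations in Claim 1 are supported in $B_R$ and that $|x|$ has no critical points on $\Sigma\setminus B_R$.
By Claim 3 there are $a,\theta>0$ with $\sqrt{2\theta}\,R<a$ such that $\overline{B_a}\times[-2\theta,0]$ is disjoint from the support of $\M$.
Choose times $t_j\in[-2\theta,-\theta]$ at which $\M_j$ is smooth.

\emph{Claim 4.} If $j$ is large, then $\M_j$ has no outward singularities up to time $t_j$, and it has genus zero at time $t_j$.

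\begin{proof}[Proof of Claim 4]
By \eqref{eq:outside} and Lemma~\ref{lem:blowup}, outward singularities of $\M_j$ during $[-1,-\theta]$ would subconverge to an outward singularity of $\M$.
Thus the first statement follows from Claim 3.

We refer to the side of $\M_j$ corresponding to $U$ as its first side, and to the other one as its second side.
Let $\gamma_1,\dots,\gamma_k$ be loops which generate $H_1(B_R\setminus\overline U)$.
They also generate the first homology of the second side at time $-1$.
Indeed, outside $B_R$ the initial surface consists of disjoint discs.
These cut $(\R^3\cup\{\infty\})\setminus B_R$ into balls, each of which meets $\partial B_R$ in a connected set, so the statement follows from the Mayer--Vietoris sequence.

By Claim 3, for large $j$ the loops $\sqrt{-t}\,\gamma_i$ avoid the support of $\M_j$ during $[-1,t_j]$.
At time $t_j$ they lie in $B_a$.
This ball also avoids the support, so it belongs to the second side.

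Suppose that the genus at time $t_j$ is positive.
By Alexander duality there are loops $\ell$ in the first side and $\ell'$ in the second side with nonzero linking number.
By Theorem~\ref{thm:known}\,\ref{k:loops}, they are homologous within their respective sides in spacetime to loops $\ell_0$ and $\ell_0'$ at time $-1$.
Disjoint homologies in spacetime preserve linking numbers.
Hence
\[
\operatorname{lk}(\ell_0,\gamma_i)=\operatorname{lk}\bigl(\ell,\sqrt{-t_j}\,\gamma_i\bigr)=0
\]
for every $i$, because $\ell$ is disjoint from $B_a$.
Since $\ell_0'$ is homologous to a combination of the $\gamma_i$, we obtain $\operatorname{lk}(\ell,\ell')=\operatorname{lk}(\ell_0,\ell_0')=0$, a contradiction.
\end{proof}

\emph{Conclusion.}
Fix $j$ so large that Claim 4 holds for both endpoints, and return to the original scale.
We obtain two flow segments of duration less than $\kappa^2$.
The first one leads from $\Omega^{j,0}$ to a body $\Omega'$ of genus zero and has no outward singularities.
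The second one leads from $\Omega^{j,\pi}$ to a body $\Omega''$ of genus zero and has no inward singularities.
The body $\Omega''$ is nonempty, since it contains $\kappa B_a$.

Let $\Gamma$ be the loop
\[
\Omega^{j,0}\ \longrightarrow\ \Omega'\ \longrightarrow\ \Omega''\ \longrightarrow\ \Omega^{j,\pi}\ \longrightarrow\ \Omega^{j,0}
\]
which consists of the first flow segment, the path of genus zero from Lemma~\ref{lem:join}, the second flow segment reversed, and the isotopy $\Omega^{j,s}$ reversed.
It is admissible and, by \ref{close}, it consists of $\eta_j$-close sets.
Hence $I(\Gamma)=0$ by Proposition~\ref{prop:loop}.

On the other hand, the Euler characteristic of a closed body is half that of its boundary.
It equals $1-g$ for $\Omega^{j,0}$, and it is at least $b_0(\Omega')$ for $\Omega'$.
By Lemma~\ref{lem:count} the last two parts of $\Gamma$ do not contribute to $I$.
Lemmas \ref{lem:count} and \ref{lem:zero} therefore give
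\[
I(\Gamma)=\bigl(\chi(\overline{\Omega'})-(1-g)\bigr)+\bigl(b_0(\Omega'')-b_0(\Omega')\bigr)\geq g-1+b_0(\Omega'')\geq g\geq1 .
\]
This contradiction proves the proposition.
\end{proof}

\subsection{Determining the genus}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A self-shrinker with entropy $\Lambda$ has finite positive genus, and its index is at most five by Proposition~\ref{prop:five}.
By Theorem~\ref{thm:index} it has index five, genus one and at most two ends.

Suppose that there is no $\delta$ as in the statement.
Then there are self-shrinkers $\Sigma_j$ with $F(\Sigma_j)<\Lambda+1/j$, each of which has genus at least two or has at least three ends.
None of them is a plane, a sphere or a cylinder, so $F(\Sigma_j)\to\Lambda<2$.
By Lemma~\ref{lem:compact}, a subsequence converges to a self-shrinker with entropy $\Lambda$.
The same lemma shows that $\Sigma_j$ has genus one and at most two ends for large $j$ in this subsequence, which is a contradiction.
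\end{proof}

\end{document}
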